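# Selmer groups of almost all quadratic twists are minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be an absolutely irreducible, finitely ramified $2$-adic Galois representation over any number field. We prove that the Selmer groups of 100% of its quadratic twists are as small as duality allows, with no hypothesis on the reduction of $V$ modulo $2$. It follows that for every elliptic curve over every number field, 100% of quadratic twists have rank at most one. It also follows that over every imaginary quadratic field, 100% of the quadratic twists of a Hecke character of weight one have nonzero central $L$-value.

## 1. Introduction

Pacetti [P] and Hopkins [H] give formulas for $L(\psi\chi,1)$, where $\psi$ is a canonical Hecke character of an imaginary quadratic field $K$ and $\chi$ runs over certain quadratic characters of $K$. The question behind such formulas is how often these values vanish, or equivalently, by the Birch and Swinnerton-Dyer conjecture, how often a twist of a CM curve has positive rank. The minimalist conjecture predicts that this happens for 0% of all quadratic characters of $K$. We prove this, as a special case of a general theorem.

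### Previous results

Smith [S1], [S2, Theorem 2.14] determined the distribution of $2^\infty$-Selmer groups in quadratic twist families under hypotheses on the $2$-torsion of the Galois module. Among other things, these exclude extra automorphisms and Selmer elements common to all twists. For an arbitrary abelian variety he proved that the average rank is bounded [S2, Theorem 1.1].

In [S3] Smith showed that 100% of the twists of any elliptic curve over $\mathbb Q$ have Selmer corank at most one. The $2$-converse theorem of [O] then gives Goldfeld's conjecture over $\mathbb Q$. Smith notes in [S3, §1.2] that his argument extends to fields that contain no imaginary quadratic field and in which $x^2+y^2=-1$ is insoluble. For the problematic curves, which include all those with CM defined over the base field, he writes that "it is unclear how to proceed". Bartel, Frengley and Morgan [BFM] determine the distribution of $2$-Selmer groups for certain abelian varieties over $\mathbb Q$ with extra endomorphisms.

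For an elliptic curve over $K$ with CM by $K$, Burungale and Tian [BT], using [BKLS], proved nonvanishing for at least 50% of quadratic twists, provided $3$ is not inert in $K$. The expected proportion is 100% [KMR, Conjecture 7.12]. A positive proportion in a related quartic family is obtained in [CFD].

### New results

Let $F$ be a number field and $E/\mathbb Q_2$ a finite extension. Let $V$ be a continuous finite-dimensional $E$-representation of $G_F$, unramified outside a finite set $S$ containing the places above $2$ and $\infty$. Put $V^\vee=V^*(1)$. Call $V$ *symplectic* if it has a nondegenerate alternating equivariant pairing into $E(1)$.

For each $v\in S$ and each $\chi_v:G_v\to\{\pm1\}$, fix any subspace $\mathcal L_v(\chi_v)\subset H^1(G_v,V\chi_v)$. Together with the unramified conditions outside $S$, these define a Selmer group $\operatorname{Sel}(\chi)\subset H^1(G_F,V\chi)$ for every quadratic character $\chi$. Their annihilators define $\operatorname{Sel}^\vee(\chi)\subset H^1(G_F,V^\vee\chi)$.

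*Almost all* means all but a set of density zero, with characters ordered by the norm of the conductor.

**Theorem A.** *Suppose $V$ is absolutely irreducible. For almost all $\chi$, one of the following holds:*

1. *$\operatorname{Sel}(\chi)=0$ or $\operatorname{Sel}^\vee(\chi)=0$;*
2. *$V$ is symplectic and both groups have dimension one.*

**Theorem B.** *Let $A$ be a simple abelian variety over $F$, and let $Z$ be the centre of $D=\operatorname{End}_F(A)\otimes\mathbb Q$. For almost all $\chi$,*

$$\operatorname{corank}\operatorname{Sel}_{2^\infty}(A^\chi/F)\le\begin{cases}[Z:\mathbb Q]&\text{if $D$ has Albert type I},\\ 2[Z:\mathbb Q]&\text{if $D$ has type II},\\ 0&\text{if $D$ has type III or IV}.\end{cases}$$

*Hence $A^\chi(F)$ is finite for almost all $\chi$, unless $D$ is a totally real field. For every elliptic curve, almost all twists have corank at most $1$. If the curve has CM defined over $F$, almost all have corank $0$.*

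**Theorem C.** *Let $K$ be imaginary quadratic and $k\ge2$ even. Let $\psi$ be a Hecke character of $K$ with $\psi((\alpha))=\alpha^{k-1}$ for $\alpha\equiv1$ modulo its conductor. Then $L(\psi\chi,k/2)\ne0$ for almost all quadratic characters $\chi$ of $K$.*

**Theorem D.** *Almost all quadratic extensions of any number field $F$ have the same $2$-adic Leopoldt defect as $F$.*

We obtain no rate of convergence, and we do not determine the distribution of the finite parts of the Selmer groups. The theorems do not address subfamilies of density zero, such as the characters of prime conductor in [H].

### Method

The strategy of summing Cassels–Tate pairings over cubes in a grid of twists is Smith's. Three changes remove his hypotheses.

* We never compute a Selmer group modulo $2$. We work at a deep level and choose a separate lattice for each linear functional of the pairing (§5).
* We prove a reciprocity law that involves only the symmetrized form on this lattice, with no loss of a factor $2$ (§6).
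* We conclude by a perturbation argument that is uniform in the size of the Selmer group (§4).

Other ideas used are Koch's presentations of Galois groups, the Evens norm, theta groups as in the work of Poonen–Stoll and Morgan–Smith, the box inequality of Babai–Nisan–Szegedy and Gowers, and Wegner's spectral averaging.

We use Poitou–Tate duality and the Greenberg–Wiles formula [NSW, §8.6 and Theorem 8.7.9]. The rational form of the latter is

$$\dim\operatorname{Sel}(\chi)-\dim\operatorname{Sel}^\vee(\chi)=h^0(G_F,V\chi)-h^0(G_F,V^\vee\chi)+\sum_{v\in S}\bigl(\dim\mathcal L_v-h^0(G_v,V\chi)\bigr).\tag{1}$$

All cochains are continuous and normalized, and $\partial$ is the coboundary. We write $\mathbf e(x)=\exp(2\pi ix)$, and $\mathbb E$ for an average.

## 2. Coordinates on the family

### 2.1. Setup

Enlarge $S$ so that the ring of $S$-integers is principal. For each prime $p\notin S$, let $\chi_p$ be the character obtained by adjoining a square root of a generator of $p$. Every quadratic character is uniquely $\chi_0\prod_{p\mid\mathfrak a}\chi_p$, with $\chi_0$ unramified outside $S$ and $\mathfrak a$ squarefree and prime to $S$.

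There are finitely many $\chi_0$, and we absorb $\chi_0$ into $V$. It then suffices to show that Theorem A fails for $o(X)$ ideals $\mathfrak a$ of norm at most $X$.

Regard $\mathcal V=V\oplus V^\vee$ as a $\mathbb Q_2$-space. Evaluation followed by the trace gives a symmetric pairing $\langle\,,\rangle:\mathcal V\times\mathcal V\to\mathbb Q_2(1)$. The local conditions $\mathcal L_v\oplus\mathcal L_v^\perp$ are isotropic. We identify $\mathbb Z_2(1)$ with $\mathbb Z_2$ as a group.

Choose a stable $\mathcal O_E$-lattice $T_1\subset V$ and put $T=T_1\oplus T_1^\vee$. Let $R$ be the image of $\mathbb Z_2[G_F]$ in $\operatorname{End}T$, and let $F'$ be the field cut out by $G_F\to(R/2R)^\times$. Implied constants may depend on all these data.

### 2.2. Boxes

Put $\ell=\log\log X$. A prime is *small* if $\mathrm Np\le\exp(\ell^5)$, and *large* otherwise. It is *split* if it splits completely in $F'$.

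Cut the range of large norms into intervals whose endpoints have ratio $1+1/\ell$. Divide the primes of each interval into two *cells*, the split primes and the others. By the Chebotarev theorem for $F'/F$ with its classical error term, a nonempty cell with upper endpoint $Z$ contains $\gg Z/(\log Z)^2$ primes.

All but $o(X)$ of our ideals have:

* at most $2\ell$ prime factors, of which at most $\sqrt\ell$ are small;
* at least $\ell/(2[F':F])$ large split prime factors;
* at least two prime factors of norm greater than $\exp((\log X)^{0.9})$;
* no two large prime factors in the same interval.

The first three statements follow from the Turán–Kubilius inequality. The last fails for $\ll X\sum_{p\text{ large}}(\mathrm Np\log\mathrm Np)^{-1}=o(X)$ ideals.

Given such an ideal, fix its small primes and let each large prime vary over its cell. This gives a *box* $\mathcal P_1\times\dots\times\mathcal P_r$, with factors in increasing order and $\mathcal P_j$ a singleton at each small index. Distinct boxes are disjoint and consist of ideals of norm at most $8X$. So it suffices to bound the proportion of exceptions uniformly in each box.

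Fix a box. For $\mathbf p=(p_1,\dots,p_r)$ in it, put $\chi_{\mathbf p}=\prod_j\chi_{p_j}$.

### 2.3. A presentation

Let $\Sigma$ consist of $S$ and all primes of norm at most $8X$, and put $G=G_{F,\Sigma}$. Let $\mathcal G$ be the Galois group over $F$ of the maximal pro-$2$ extension of $F'$ unramified outside $\Sigma$. For $p\in\Sigma\setminus S$, choose a Frobenius element $\sigma_p$ and a generator $\tau_p$ of tame inertia in $G_p$.

**Lemma 1.** *The group $\mathcal G$ is generated by the $\tau_p$ and by $s=O(1)$ further elements $g_1,\dots,g_s$.*

*Let $\Phi$ be the free profinite group on these generators, and put $\mathcal R=\ker(\Phi\to\mathcal G)$. Lift each $\sigma_p$ to $\Phi$ and put $w_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-\mathrm Np}\in\mathcal R$. There is a set $\Omega_0\subset\mathcal R$ of size $O(1)$ with the following property. A continuous equivariant homomorphism from $\mathcal R$ to a $\mathcal G$-module of $2$-power order vanishes if it kills $\Omega_0$ and all the $w_p$.*

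*Proof.* Choose the $g_i$ to generate the Galois group over $F$ of the maximal elementary abelian $2$-extension of $F'$ unramified outside $S$. Together with the $\tau_p$, they generate $\mathcal G$ modulo the Frattini subgroup of the pro-$2$ subgroup fixing $F'$. So they generate $\mathcal G$.

For the second assertion, pass to a simple quotient of the image. It suffices to treat each of the finitely many simple $\mathbb F_2[\operatorname{Gal}(F'/F)]$-modules $M$, and to show that the group $\mathcal A$ of equivariant maps $\mathcal R\to M$ killing all $w_p$ has bounded order.

Transgression maps $\mathcal A$ to $H^2(\mathcal G,M)$. This group injects into $H^2(G,M)$, since $\ker(G\to\mathcal G)$ has no quotient of order $2$. The classes obtained are locally trivial on $\Sigma\setminus S$. There are boundedly many such classes, because the everywhere locally trivial ones are dual to a subgroup of $H^1(G_{F,S},M^\vee)$.

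The kernel of transgression on $\mathcal A$ is $Z'/Z^1(G,M)$, where $Z'$ consists of the cocycles $c$ on $\Phi$ that kill all $w_p$. Since $c(w_p)=(\sigma_p-1)c(\tau_p)$, we have $|Z'|=|M|^s\prod_p|M^{\sigma_p}|$. The Greenberg–Wiles formula gives $|H^1(G,M)|\gg\prod_p|M^{\sigma_p}|$. So the kernel is also bounded. ∎

For each $v\in S$, fix finitely many topological generators $\gamma$ of $G_v$ and lift their images to $\Phi$. Let $\Omega$ consist of $\Omega_0$ and these lifts.

### 2.4. Selmer vectors

Put $\mathcal C=T^{s+r-1}$. For $z=(u_1,\dots,u_s,x_1,\dots,x_{r-1})\in\mathcal C$, set $x_r=0$. Define a cocycle $c=c_{\mathbf p,z}:\Phi\to T\chi_{\mathbf p}$ by

$$c(g_i)=u_i,\qquad c(\tau_{p_j})=2x_j,\qquad c(\tau_p)=0\ \text{ for all other }p.$$

It gives an affine action $g*y=gy+c(g)$, in which $\tau_{p_j}$ is the reflection through the point $x_j$. Put

$$\delta_j=\sigma_{p_j}*x_j-x_j.$$

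Then $c(w_{p_j})=2\delta_j$, and $c(w_p)=0$ for all other $p$.

Call $z$ a *Selmer vector* for $\mathbf p$ if $c$ descends to $\mathcal G$ and satisfies the local conditions at $S$. Every Selmer cocycle factors through $\mathcal G$, and every class has a unique representative vanishing on $\tau_{p_r}$. So the Selmer vectors form a lattice in $\operatorname{Sel}(\chi_{\mathbf p})\oplus\operatorname{Sel}^\vee(\chi_{\mathbf p})$, saturated in $\mathcal C$.

Each $\xi\in R^{s+r-1}$ defines a linear map $\mathcal C\to T$. Put

$$U_{\xi,\xi'}(z,z')=\langle\xi z,\xi'z'\rangle+\langle\xi'z,\xi z'\rangle.$$

This is a symmetric form of rank at most $2\dim\mathcal V$.

**Proposition 2.** *Fix $k\ge0$. For all but a proportion $o(1)$ of the points $\mathbf p$ of the box, $U_{\xi,\xi'}(z,z')\in2^k\mathbb Z_2$ for all $\xi,\xi'$ and all Selmer vectors $z,z'$.*

*Deduction of Theorem A.* Take $k$ large in terms of $V$. Suppose that $\mathbf p$ satisfies this conclusion and that both Selmer groups are nonzero. Choose primitive Selmer vectors $z$ for $V$ and $z'$ for $V^\vee$.

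Selmer vectors form an $\mathcal O_E$-module. So the $E$-valued version of $U_{\xi,\xi'}(z,z')$, without the trace, has valuation at least $k-O(1)$. This remains true when $\xi,\xi'$ have entries in $\mathcal O_ER$.

Suppose $V\not\cong V^\vee$. By the density theorem, $\mathcal O_ER$ has finite index in $\operatorname{End}T_1\times\operatorname{End}T_1^\vee$. Take $\xi$ to vanish on $V^\vee$ and $\xi'$ to vanish on $V$. We can then obtain a value of bounded valuation, which is a contradiction.

Otherwise identify $V^\vee$ with $V$ by a symmetric or alternating pairing. Rescale $z'$ by a bounded amount to make it primitive in $T_1^{s+r-1}$. By Burnside's theorem, the bound $k-O(1)$ holds for all $\mathcal O_E$-linear maps $\xi,\xi':T_1^{s+r-1}\to T_1$.

* In the symmetric case, choose a linear form $f$ with $f(z)f(z')$ a unit, and a fixed anisotropic vector $y$. Taking $\xi=\xi'=f(\cdot)y$ gives a contradiction.
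* In the alternating case, suppose that either Selmer group has dimension at least two. We can then choose $z,z'$ independent modulo the maximal ideal. Taking $\xi z'=\xi'z=0$, with $\xi z$ and $\xi'z'$ arbitrary, gives a contradiction. ∎

## 3. Character sums

**Lemma 3.** *Let $L$ be a number field of degree $D$, and $\mathcal B$ a set of primes of $L$ of norm at most $Z$, where $Z\ge3$. Let $\eta_1,\dots,\eta_A:G_L\to\{\pm1\}$ be distinct characters. Suppose that $A$, $D^D$ and all $|\operatorname{disc}L|\,\mathrm N\mathfrak f(\eta_i)$ are at most $\Delta$. If $t\ge D$ is an integer with $Z^t\ge\Delta^{10}$, then*

$$\sum_i\Bigl|\sum_{\mathfrak P\in\mathcal B}\eta_i(\mathfrak P)\Bigr|^{2t}\le\bigl(Ct^2|\mathcal B|Z\log Z\bigr)^t,$$

*with $C$ absolute.*

*Proof.* Put $Z_1=Z^t$. The $t$-th power of the inner sum is $\sum_{\mathrm N\mathfrak n\le Z_1}a_{\mathfrak n}\eta_i(\mathfrak n)$, with $\sum a_{\mathfrak n}^2\le t!\,|\mathcal B|^t$. By duality, the left side is at most $\sum a_{\mathfrak n}^2$ times the largest absolute row sum of the matrix

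$$\sum_{\mathfrak n}\eta_i(\mathfrak n)\eta_j(\mathfrak n)\exp(1-\mathrm N\mathfrak n/Z_1).$$

The diagonal entries are $\ll Z_1\zeta(1+1/\log Z_1)^D$.

For $i\ne j$, use Mellin inversion on the line $\Re s=1/2$. The convexity bound [R, Theorem 5] bounds the primitive $L$-function there by $\Delta(C(1+|s|))^D$. The missing Euler factors contribute at most $\Delta^2$. So these entries are $\ll Z_1^{1/2}\Delta^3(CD)^D$.

Each row sum is therefore at most $Z_1(C\log Z_1)^D$, and the lemma follows. ∎

In our applications the characters are indexed by part of a cell $\mathcal P_a$, the primes by part of a cell $\mathcal P_b$ with norms preserved, and $t\le(\log X)^2$. Hölder's inequality then gives

$$\frac1{|\mathcal P_a||\mathcal P_b|}\sum_i\Bigl|\sum_{\mathfrak P\in\mathcal B}\eta_i(\mathfrak P)\Bigr|\le|\mathcal P_a|^{-1/(2t)}(\log X)^{O(1)}.\tag{2}$$

Let $J$ be a set of at most three large indices. A *$J$-character* for $\mathbf p$ is a quadratic character of $G_{F'}$ that ramifies above some $p_j$ with $j\in J$, and is unramified outside $S$, the small $p_j$, and the $p_j$ with $j\in J$. Call $\mathbf p$ *generic* if, for every $J$, every $J$-character is nontrivial on $\sigma_{p_i}$ for some large split index $i\notin J$.

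**Lemma 4.** *All but a proportion $o(1)$ of the box is generic.*

*Proof.* Fix $J$. Call $(p_j)_{j\in J}$ *biased* if some $J$-character $\eta$ and some large split index $i\notin J$ satisfy $|\mathbb E_{p\in\mathcal P_i}\eta(\sigma_p)|>1/2$.

To count biased tuples, fix $i$, fix the largest index $j\in J$ at which $\eta$ ramifies, and fix the other primes indexed by $J$. Different $p_j$ give different characters, and we may take $\log\Delta\ll\sqrt\ell\log|\mathcal P_j|$. So (2) applies with $L=F'$ and

$$t\ll1+\sqrt\ell\,\log|\mathcal P_j|/\log|\mathcal P_i|.$$

The proportion of biased tuples is therefore $O(\exp(-\ell^3))$.

For an unbiased tuple there are $\exp(O(\sqrt\ell))$ $J$-characters. Each is trivial on all the relevant $\sigma_{p_i}$ with probability at most $(3/4)^{c\ell}$, for a fixed $c>0$. Now sum over the $O(\ell^3)$ sets $J$. ∎

## 4. The pairing

Fix an integer $n>k+8$. We let $X\to\infty$ first and $n\to\infty$ afterwards. The *type* $\mathcal D$ of $\mathbf p$ consists of:

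* **(a)** the restrictions $\chi_{p_j}|_{G_v}$ for $v\in S$, and the values $\chi_{p_i}(\sigma_{p_j})$ for $i\ne j$;
* **(b)** the linear maps $\mathcal C\to T/2^nT$ given by $z\mapsto c(w)$ for $w\in\Omega$, and by $z\mapsto\delta_j$.

There are $\exp(O_n(\ell^2))$ types. Fix one.

Let $\mathcal K\subset\mathcal C$ be the lattice of those $z$ for which:

* $c(\Omega_0)$ and all $\delta_j$ lie in $2^nT$;
* for each $v\in S$, some cocycle $c_v:G_v\to T\chi_{\mathbf p}$ satisfies the local condition and agrees with $c$ modulo $2^n$ on the generators $\gamma$.

This lattice depends only on the type, and it contains the Selmer vectors. Choose the $c_v$ linearly in $z\in\mathcal K$, in a way that depends only on the type.

At $v=p_j$ put $c_v(g)=x_j-gx_j$. At the remaining places of $\Sigma$, let $c_v$ be the unramified cocycle with $c_v(\sigma_v)=c(\sigma_v)$.

Fix a continuous set-theoretic section $\mathcal G\to\Phi$ preserving $1$. Composing it with $c$ gives a cochain $\tilde c$ on $G$. For $z\in\mathcal K$, Lemma 1 gives $c(\mathcal R)\subset2^nT$. Hence

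$$\partial\tilde c\equiv0,\qquad\tilde c|_{G_v}\equiv c_v\pmod{2^nT}.$$

Put $\mu=\mathbb Q_2(1)/\mathbb Z_2(1)$, and form cup products with values in $\mu$ using $2^{4-2n}\langle\,,\rangle$. We have $H^3(G,\mu)=\bigoplus_{v\text{ real}}H^3(G_v,\mu)=0$. So for $z,z'\in\mathcal K$ there is a cochain $\varepsilon$ with $\partial\varepsilon=\tilde c\cup\partial\tilde c'$. As for the Cassels–Tate pairing, set

$$[z,z']=\sum_{v\in\Sigma}\operatorname{inv}_v(c_v\cup\tilde c'+\varepsilon),\qquad P_{\mathbf p}(z,z')=[z,z']+[z',z].\tag{3}$$

By global reciprocity this is independent of $\varepsilon$. It is bilinear and killed by $2^{2n-4}$.

**Selmer vectors lie in the radical of $P_{\mathbf p}$.** If $z'$ is a Selmer vector, take $\varepsilon=0$, so that the local classes are $c_v\cup c'$. If $z$ is a Selmer vector, take $\varepsilon=-c\cup\tilde c'$, so that the local classes are $(c_v-c)\cup c'_v$. In both cases they vanish because the local conditions are isotropic.

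Let $\mathcal S$ be the group of symmetric forms $\mathcal K\times\mathcal K\to2^{4-2n}\mathbb Z/\mathbb Z$. It has order $\exp(O_n(\ell^2))$. Let $\mathcal U\subset\mathcal S$ be the subgroup generated by the forms $2^{8-n}U_{\xi,\xi'}$.

**Proposition 5.** *Suppose that the type $\mathcal D$ contains a generic point. Let $\lambda:\mathcal S\to\mathbb Q/\mathbb Z$ be a homomorphism that is nonzero on $\mathcal U$. For $X$ large in terms of $n$,*

$$\bigl|\mathbb E_{\mathbf p}\,1_{\mathcal D}(\mathbf p)\,\mathbf e(\lambda(P_{\mathbf p}))\bigr|\le\exp(-\ell^3).$$

*Deduction of Proposition 2.* Call $P\in\mathcal S$ *bad for* $(\xi,\xi')$ if its radical contains $z,z'$ with $U_{\xi,\xi'}(z,z')\notin2^k\mathbb Z_2$. Call it *bad* if it is bad for some pair. By bilinearity in $(\xi,\xi')$, a bad form is bad for a set of pairs of Haar measure at least $1/4$.

Fix $P$ and $U=U_{\xi,\xi'}$. Suppose that the forms $P+y_i2^{8-n}U$ are bad for $(\xi,\xi')$, with witnesses $z_i,z'_i$, and that the integers $y_i$ are distinct modulo $2^{n-8-k}$. Evaluating the $i$-th and $j$-th forms at $(z_i,z'_j)$ gives

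$$(y_i-y_j)U(z_i,z'_j)\in2^{n-8}\mathbb Z_2.$$

So the off-diagonal entries of the matrix $(U(z_i,z'_j))$ lie in $2^k\mathbb Z_2$, while the diagonal entries do not. This matrix is nonsingular, so there are at most $2\dim\mathcal V$ such $y_i$.

Averaging over $(\xi,\xi')$ shows that the proportion of bad forms in any coset of $\mathcal U$ is at most $2^{k+11-n}\dim\mathcal V$.

By Proposition 5 and Fourier inversion, the function $P\mapsto\Pr(\mathbf p\in\mathcal D,\ P_{\mathbf p}=P)$ differs from its average over $P+\mathcal U$ by at most $\exp(-\ell^3)$. These errors sum to $o(1)$ over all $P$ and $\mathcal D$. Types without a generic point have total mass $o(1)$, by Lemma 4.

So $P_{\mathbf p}$ is bad with probability at most $2^{k+11-n}\dim\mathcal V+o(1)$. Now let $n\to\infty$. ∎

Sections 5–7 prove Proposition 5.

## 5. A lattice and its cubes

### 5.1. The lattice attached to $\lambda$

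Choose a basis $\mathbf z=(z_1,\dots,z_m)$ of $\mathcal K$, and write $\lambda(P)=\sum\lambda_{ij}P(z_i,z_j)$ with $\lambda_{ij}\in\mathbb Z$. On $W=\mathcal V^m$ define

$$B(y,y')=2^{5-2n}\sum_{i,j}(\lambda_{ij}+\lambda_{ji})\langle y_i,y'_j\rangle.$$

From now on, $u_i,x_j,\delta_j,c,\tilde c,c_v$ denote the $W$-valued tuples attached to $\mathbf z$. Then

$$Q(\mathbf p):=\lambda(P_{\mathbf p})=\sum_v\operatorname{inv}_v(c_v\cup\tilde c+\varepsilon),\qquad\partial\varepsilon=\tilde c\cup\partial\tilde c,\tag{4}$$

where cup products are formed using $B/2$.

Put $\mathcal E=2^nT^m$. Let $M\subset T^m$ be the $R$-module generated by

$$\tfrac12\mathcal E,\qquad\text{the }u_i,\qquad x_j\ \ (j\text{ large}),\qquad2x_j\ \ (j\text{ small}).$$

It is stable under the affine action. Define $d$ by requiring that $B(M,M)$ generate $2^{-d-1}\mathbb Z_2$.

We have $\lambda(2^{8-n}U_{\xi,\xi'})=2^{n+3}B(\xi\mathbf z,\xi'\mathbf z)$, and $2\xi\mathbf z\in M$. Since $\lambda(\mathcal U)\ne0$, it follows that $n+1\le d\le2n$.

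The form $B_0=2^{d+1}B$ is integral on $M$. Its reduction $\bar B_0$ on $\bar M=M/2M$ is nonzero, and the image of $\frac12\mathcal E$ lies in its radical. Also

$$B_0(\mathcal E,\mathcal E)\subset2^{d+6}\mathbb Z_2.\tag{5}$$

For a large index $j$, let $O_j\subset\bar M$ be the orbit of $x_j$ under the affine action. The twist is trivial modulo $2$, so $O_j$ does not depend on $\mathbf p$.

**Lemma 6.** *Let $J$ be a set of at most three large indices. The differences of points of $\bigcup_{j\notin J}O_j$ span $\bar M$ modulo the image of $\frac12\mathcal E$.*

*Proof.* Use a generic $\mathbf p$ of type $\mathcal D$. Let $M'\subset M$ be spanned by $\frac12\mathcal E$ and the differences of points in the union of the orbits $\Phi*x_j$, for $j\notin J$ large. This is an $R$-module. Fix a large index $j_0\notin J$, and put $c'(g)=g*x_{j_0}-x_{j_0}\in M'$.

Since $c'(\mathcal R)\subset\mathcal E\subset2M'$, the cocycle $c'$ modulo $2M'$ descends to $\mathcal G$. On $G_{F'}$ it is an equivariant homomorphism. We have

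$$c'(\tau_{p_j})=2(x_j-x_{j_0}),\qquad c'(\sigma_{p_j})=\delta_j+(1-\sigma_{p_j})(x_j-x_{j_0}).$$

For large $j\notin J$ the first value lies in $2M'$. If $j$ is also split, so does the second, since $\sigma_{p_j}$ acts through $1+2R$.

Apply genericity to the coordinates of this homomorphism. It shows that $c'(\tau_{p_j})\in2M'$ for $j\in J$ as well. Thus $x_j-x_{j_0}\in M'$ for all large $j$.

Since $x_r=0$, all large $x_j$ lie in $M'$. So do all values $c(g)=c'(g)+(1-g)x_{j_0}$. Hence $M'=M$. ∎

Put $a=r-1$ and $b=r$. Lemma 6 with $J=\{a,b\}$ gives an index $o\ne a,b$ and a point $\bar y_o\in O_o$ outside the radical of $\bar B_0$. Applied with $J=\{a,b,o\}$, it gives a fourth index $o'$ and a point $\bar y_{o'}\in O_{o'}$ such that

$$\bar B_0(x_a+\bar y_{o'},\,\bar y_o)=1.\tag{6}$$

Choose a set $I$ of $d-2$ large indices containing $o,o'$ and not containing $a,b$. Put $\mathcal J=I\cup\{a,b\}$.

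### 5.2. Refined classes

Fix the primes $p_j$ with $j\notin\mathcal J$. Partition the points of type $\mathcal D$ in $\prod_{i\in\mathcal J}\mathcal P_i$ according to:

* $c(w)$ modulo $2^dM$, for $w\in\Omega$;
* $\delta_j$ modulo $2^dM$, for $j\notin\mathcal J$;
* $\delta_j$ modulo $2^{d-1}M$, for $j\in\mathcal J$.

There are $\exp(O_n(\ell^2))$ classes. So Proposition 5 follows if every class $Y$ satisfies

$$\bigl|\mathbb E\,1_Y\,\mathbf e(Q)\bigr|\ll_n\exp(-c_n\ell^5)\quad\text{for some }c_n>0.\tag{7}$$

### 5.3. Cubes

A *cube* is given by primes $p_i^0\ne p_i^1$ in $\mathcal P_i$ for each $i\in\mathcal J$. Its vertices are the points $\mathbf p^\omega$, for $\omega\in\square=\{0,1\}^{\mathcal J}$. Define $\kappa_i:G\to\{0,1\}$ by $(-1)^{\kappa_i}=\chi_{p_i^0}\chi_{p_i^1}$.

Let $t_i$ be the function $\omega\mapsto(-1)^{\omega_i}$, and put $\pi_i=1+t_i$. For $A\subset\mathcal J$, let $M_A=M[t_i:i\in A]$, viewed as a module of functions on $\{0,1\}^A$. We use two facts.

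* The alternating sum of the values of an element of $M_A$ is $2^{|A|}$ times its coefficient of $\prod_{i\in A}t_i$.
* The indicator function of a vertex, multiplied by $2^{|A|}$, is a product $\prod_{i\in A}(1\pm t_i)$.

Assemble the cocycles at the vertices into one cocycle $c:\Phi\to\bigoplus_\omega W\chi_{\mathbf p^\omega}$, and do the same for $\tilde c$ and $c_v$. An element $g$ acts as it does at the vertex $0$, multiplied by $\prod t_i^{\kappa_i(g)}$.

The cocycle $c$ takes values in $N:=M_{\mathcal J}$. Indeed, its values on the generators are constants in $M$ or have the form $(1\pm t_i)x_i$.

**Lemma 7.** *If all vertices of a cube but one lie in $Y$, then so does the last.*

*Proof.* Each datum in (a) involves at most two coordinates, so the last vertex has the correct data (a). It follows that $\delta_j-c(\sigma_{p_j})$ is constant on the vertices with a given $j$-th prime.

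Apply the first fact above to $c(w)$ and $c(\sigma_{p_j})$. Use the whole cube, except that for $j\in\mathcal J$ we use the face containing the last vertex on which $p_j$ is fixed. This gives the congruences of §5.2.

The same argument, for any $z\in\mathcal C$ and with $T$ in place of $M$, gives (b), because $d-1\ge n$. ∎

## 6. A reciprocity law

Fix a cube contained in $Y$. Put

$$N_0=M_{I\cup\{a\}},\qquad N'=\mathcal E[t_i:i\in\mathcal J]+2^dM^\square.$$

Then $N'\subset N\cap\mathcal E^\square$. The restriction of $N'$ to either face $\omega_b=0,1$ lies in $2N_0$.

The definition of $Y$ shows that $c$ maps $\Omega_0$ and every $w_p$ into $N'$. For $p=p_i^0$ or $p_i^1$, this uses that $c(w_p)$ equals $2\delta_i$ on one face and zero on the opposite face. By Lemma 1, $\tilde c$ is a cocycle modulo $N'$.

The places of $\Sigma$ are of three kinds.

* The *constant* places are those of $S$ and the $p_j$ with $j\notin\mathcal J$. Here all $\kappa_i$ vanish on $G_v$, and $c_v$ is independent of $\omega$. Comparing on generators shows that $c_v\equiv\tilde c$ modulo $N'$.
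* The *variable* places are the $p_i^0$ and $p_i^1$.
* At the *remaining* places, $c_v$ is unramified and $c_v\equiv\tilde c$ modulo $N'$.

### 6.1. Forms

For $u,v\in N_0$, let $u\cdot v$ be the coefficient of $\prod_{i\in I\cup\{a\}}t_i$ in $B_0(u,v)$. This is a symmetric equivariant pairing into $\mathbb Z_2(1)$, where $G$ acts on $N_0$ as on the face $\omega_b=0$.

Write $u=u^0+u^1t_o$ and $v=v^0+v^1t_o$. Let $\beta(u,v)$ be the coefficient in $B_0(u^0,v^1)$ of the product of all the other $t_i$, $i\in I\cup\{a\}$. Put $q(u)=\beta(u,u)$. Then

$$u\cdot v=\beta(u,v)+\beta(v,u),\qquad\beta(t_ou,t_ov)=\beta(v,u),\qquad\beta(u,t_ou)\in2\mathbb Z_2.\tag{8}$$

The last statement holds because complementary monomials contribute equally. The form $\beta$ is invariant under $t_i$ for $i\ne o$. By (5),

$$\beta(u,v)\in16\mathbb Z_2\quad\text{if all values of $u$ and $v$ lie in }\tfrac12\mathcal E.\tag{9}$$

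Write elements of $N$ as $(e,f)=e+ft_b$, with $e,f\in N_0$. The alternating sum over $\square$ of the forms $B/2$ is

$$\{(e,f),(e',f')\}=\tfrac14(e\cdot f'+f\cdot e').$$

Thus $\sum_\omega(-1)^{|\omega|}Q(\mathbf p^\omega)$ is given by (4), with cup products formed using $\{\,,\}$.

### 6.2. Two cocycles

On $N\rtimes G$, let $c$ also denote the tautological cocycle $(y,g)\mapsto y$. For $g,h\in N\rtimes G$, write $c(g)=(e,f)$ and $gc(h)=(e',f')$. Define

$$\nu(g,h)=(e+\kappa_b(g)e')\cdot f'.$$

This is a $2$-cocycle with coefficients in $\mathbb Z_2(1)$ twisted by $(-1)^{\kappa_b}$. Indeed, it is the twisted cup product $\frac12(e\cdot f'-f\cdot e')$ minus the twisted coboundary of $g\mapsto\frac12e\cdot f$. Equivalently,

$$\partial\nu=2\kappa_b\cup\nu.\tag{10}$$

Now make the same construction with $t_o$ in place of $t_b$, and reduce modulo $2$. Put $\bar N_0=N_0/2N_0$ and

$$\mathcal H=\bar N_0\rtimes\Gamma,\qquad\Gamma=\operatorname{Gal}(F'/F)\times\langle t_i:i\in I\cup\{a\}\rangle.$$

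We obtain an $\mathbb F_2$-valued $2$-cocycle on $\mathcal H$,

$$\theta(g,h)=\theta[u,u']:=\beta(u,u')+\kappa_o(g)q(u'),\qquad u=c(g),\quad u'=gc(h).$$

Restricting $\tilde c$ to the face $\omega_b=0$ gives a homomorphism $\varrho:G\to\mathcal H$. It does not depend on $p_b^1$. Outside $S$, it can ramify only at the small $p_j$ and at the $p_i^0,p_i^1$ with $i\ne b$, because $2x_j\in2M$ for large $j$.

### 6.3. Invariants at variable places

Let $p=p_i^0$ or $p_i^1$, and write $\sigma=\sigma_p$, $\tau=\tau_p$. The element $\tau$ acts on $N$ by $\pm t_i$. Put $\delta=\sigma*x_i-x_i\in N$. In $N\rtimes G_p^{\rm tame}$, set

$$h=(\delta,\sigma),\qquad\tilde\sigma=x_ihx_i^{-1},\qquad\tilde\tau=x_i\tau x_i^{-1}.$$

The translation parts of $\tilde\sigma$ and $\tilde\tau$ are $c(\sigma_p)$ and $c(\tau_p)$. Their relator is

$$\tilde\sigma\tilde\tau\tilde\sigma^{-1}\tilde\tau^{-\mathrm Np}=n_0:=\delta-\tau\delta\in N'.$$

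A $\mu$-valued $2$-cocycle $\alpha$, on a group containing these elements, defines an extension with $[g][g']=\alpha(g,g')[gg']$. Define $\operatorname{rel}(\alpha)\in\mu$ by

$$[\tilde\sigma][\tilde\tau][\tilde\sigma]^{-1}[\tilde\tau]^{-\mathrm Np}=\operatorname{rel}(\alpha)\,[n_0].$$

The left side does not depend on the choice of lifts, since $\sigma$ acts on $\mu$ by $\mathrm Np$. The map $\operatorname{rel}$ is additive, and $\operatorname{rel}(\partial f)=-f(n_0)$.

On $H^2(G_p^{\rm tame},\mu)=H^2(G_p,\mu)$, the map $\operatorname{rel}$ is injective, by the presentation of the tame group. So it equals $\operatorname{inv}_p$ whenever its value is $0$ or $\frac12$.

Suppose that $\alpha$ is defined on all of $N\rtimes G_p^{\rm tame}$ and vanishes when its second argument is a power of $\tau$. Lifting the identity $h\tau=n_0\tau^{\mathrm Np}h$ and conjugating by $[x_i]$ gives

$$\operatorname{rel}(\alpha)=\alpha(x_i,n_0)-\alpha(n_0,x_i)-\alpha(\tau^{\mathrm Np},h)-\alpha(n_0,\tau^{\mathrm Np}h).\tag{11}$$

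**Lemma 8.** *There is a cochain $\phi:G\to\mathbb F_2$ with $\partial\phi=\varrho^*\theta$. It can be chosen to vanish on inertia at every $p\notin S$ where $\varrho$ is unramified.*

*Proof.* Since the $S$-class group is trivial, it suffices to show that $\varrho^*\theta$ is locally trivial.

At constant places it vanishes identically, and where $\varrho$ is unramified its class is zero. At a variable place with $i\ne b$, let $\bar\delta$ be the image of $\delta$ in $\bar N_0$. Then $t_i\bar\delta=\bar\delta$, and (11) gives the value $\kappa_o(\tau)q(\bar\delta)$. This is zero for $i\ne o$, and it is zero for $i=o$ by (8).

Finally, if $\varrho$ is unramified at $p$, then $\phi$ restricts to a character of inertia at $p$. We can remove it by adding $\chi_p$, written additively. ∎

Thus $g\mapsto\phi(g)[\varrho(g)]$ is a homomorphism to the central extension of $\mathcal H$ defined by $\theta$. Outside $S$ it ramifies only where $\varrho$ does.

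### 6.4. The law

**Proposition 9.** *For every cube contained in $Y$,*

$$\sum_\omega(-1)^{|\omega|}Q(\mathbf p^\omega)=\tfrac12\bigl(\phi(\sigma_{p_b^0})+\phi(\sigma_{p_b^1})\bigr).$$

*Proof.* **Step 1: a global cocycle.** On $N\rtimes G$, with the notation of §6.2, put $\rho(g)=\beta(f,e)$ and

$$\zeta(g,h)=\tfrac14\nu(g,h)+\tfrac12\theta[f,f']+\tfrac12\kappa_b(g)\bigl(\rho(h)+\phi(h)\bigr)\in\mu.$$

An element $g$ interchanges the two components of $N$ exactly when $\kappa_b(g)=1$. So the cocycle identity for $\theta$, applied to second components, gives

$$\partial\theta[f,f']=\kappa_b\cup(\theta[e,e']+\theta[f,f']).$$

Expanding with (8), we have modulo $2$

$$\partial\phi+\theta[e,e']+\theta[f,f']=\beta(e,f')+\beta(f,e')+\kappa_o(g)\,e'\cdot f',$$

$$\partial\rho=\beta(f,e')+\beta(f',e)+(\kappa_o(g)+\kappa_b(g))\,e'\cdot f'.$$

The first line uses $\partial\phi=\theta[e+f,e'+f']$. The two right sides add up to $\nu$. Together with (10), this proves that $\partial\zeta=0$.

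**Step 2: comparison with the pairing.** Put

$$\tilde G=\{(y,g)\in N\rtimes G:\ y\equiv\tilde c(g)\bmod N'\}.$$

This is an extension of $G$ by $N'$. Let $\tilde G_v$ be its pullback to $G_v$.

For a $2$-cocycle $\alpha$ vanishing on $N'\times N'$, define its *defect* to be $\alpha(g,y)-\alpha(gyg^{-1},g)$, for $y\in N'$. If the defect is zero, the elements $[y]$ form a normal subgroup of the extension. Dividing by it gives a class on $G$, or on $G_v$. This descent is additive and compatible with restriction.

By (9), $\zeta$ vanishes on $N'\times N'$. Write $c(g)=(e,f)$ and $gyg^{-1}=(e',f')$, so that $e'\equiv f'$ modulo $2N_0$. Again by (9), the defect of $\zeta$ is

$$\tfrac14(e\cdot f'-f\cdot e')+\tfrac12f\cdot f'=\{c(g),gyg^{-1}\}.\tag{12}$$

Consider the cocycle $\zeta_0=\tilde c\cup(c-\tilde c)-\varepsilon$ on $\tilde G$, and the cocycle $c_v\cup c$ on $\tilde G_v$. Both have the defect (12), because $\{\,,\}$ is integral on $\mathcal E^\square$. For the same reason,

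$$c_v\cup c-\zeta_0=c_v\cup\tilde c+\varepsilon.$$

Now $\zeta_0-\zeta$ descends to a global class, whose invariants sum to zero. Hence

$$\sum_\omega(-1)^{|\omega|}Q(\mathbf p^\omega)=\sum_{v\in\Sigma}\operatorname{inv}_v(c_v\cup c-\zeta),\tag{13}$$

where each term on the right is descended to $G_v$.

**Step 3: constant and remaining places.** Here $g\mapsto(c_v(g),g)$ splits $\tilde G_v\to G_v$, and we pull back along this splitting.

At a constant place, $c_v\cup c_v$ is an alternating sum of equal terms, so it vanishes. Also $\zeta$ vanishes, because $f=f'=0$ and $\kappa_b=0$. At a remaining place, the pullback is inflated from $\widehat{\mathbb Z}$. So all these terms of (13) are zero.

**Step 4: variable places.** Use the notation of §6.3. Vertices unramified at $p$ contribute nothing to $\operatorname{rel}(c_p\cup c)$. At the other vertices, $c_p\cup c=-\partial(x_i\cup c)$. Hence

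$$\operatorname{rel}(c_p\cup c)=\{x_i,n_0\}.$$

By (12), this equals the first two terms of (11) for $\alpha=\zeta$. Write $\delta=(e,f)$ and $\tau\delta=(e',f')$. We obtain

$$\begin{aligned}\operatorname{rel}(c_p\cup c-\zeta)={}&\tfrac14(e-e')\cdot f'+\tfrac12\beta(f-f',f')+\tfrac12\kappa_o(\tau)q(f')\\&+\kappa_b(\tau)\Bigl(\tfrac14e'\cdot f'+\tfrac12\beta(f,e)+\tfrac12\phi(\sigma)\Bigr).\end{aligned}$$

Suppose first that $i\ne b$, so that $(e',f')=\pm(t_ie,t_if)$. Invariance under $t_i$ gives

$$(e-e')\cdot f'=-\tfrac12(e-e')\cdot(f-f').$$

So the first term vanishes by (9), applied to the components of $n_0$. If $i\ne o$, the second term vanishes for the same reason. If $i=o$, the second and third terms add up to $\frac12\beta(f,\pm t_of)$, which vanishes by (8). The invariant is therefore zero.

Suppose now that $i=b$, so that $(e',f')=\pm(f,e)$. The total in $\mu$ is

$$\pm\tfrac14e\cdot e+\tfrac12q(e)+\tfrac12\phi(\sigma)=\tfrac12\phi(\sigma),$$

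since $e\cdot e=2q(e)$. Substituting in (13) proves the proposition. ∎

## 7. Cancellation

### 7.1. The symbol is a character

Keep the cube of §6. Let $H\subset G$ be the preimage under $\varrho$ of

$$\pi_a\bar N_0\rtimes\bigl(\operatorname{Gal}(F'/F)\times\langle t_a\rangle\bigr).$$

**Lemma 10.** *The group $H$ does not depend on the primes indexed by $a$ and $b$. It has index $\exp(O_n(\sqrt\ell))$ and contains $\sigma_{p_b^0}$ and $\sigma_{p_b^1}$. The restriction of $\phi$ to $H$ is a homomorphism.*

*Proof.* The coset $gH$ is determined by the $\kappa_i(g)$ for $i\in I$ and by the value of the cocycle in $\bar N_0/\pi_a\bar N_0$. Neither involves the primes indexed by $a$ or $b$.

The values of this cocycle lie in the submodule generated by the $u_i$, the small $2x_j$, and the $x_i$ with $i\in I$. These are $O_n(\sqrt\ell)$ generators over a ring of order $O_n(1)$. This gives the index bound.

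Let $p=p_b^0$ or $p_b^1$. By (a), $\kappa_i(\sigma_p)=0$ for $i\in I$. Since $x_b=0$, we have $c(\sigma_p)=\delta_b$ on the face ramified at $p$. There it is a constant in $\mathcal E$ plus a function with values in $2^{d-1}M$, so it reduces into $\pi_a\bar N_0$. The restrictions to the two faces agree modulo $2N_0$. Hence $\sigma_p\in H$.

Finally, $\varrho^*\theta$ vanishes on $H\times H$, because $\beta(\pi_au,\pi_av)=\beta(u,\pi_a^2v)$ is even. ∎

### 7.2. The character ramifies

**Lemma 11.** *Order $I$ with $o$ first and $o'$ last. There are conjugates $h_i\in G$ of $\tau_{p_i^1}$, for $i\in I$, such that the ordered products $h_A=\prod_{i\in A}h_i$ satisfy*

$$\sum_{A\subset I}\phi\bigl(h_A\tau_{p_a^1}h_A^{-1}\bigr)=1.$$

*Proof.* Put $q_a(u)=\beta(\pi_au,u)$ on $\bar N_0$. This quadratic form is invariant under all $t_i$, and its polar form is $(\pi_au)\cdot v$.

In the extension defined by $\theta$, the elements $[\gamma]$ with $\gamma\in\Gamma$ commute with $[t_a]$, and

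$$[u][t_a][u]^{-1}=q_a(u)\,[ut_au^{-1}].$$

Since $\varrho(\tau_{p_a^1})=x_at_ax_a^{-1}$, it follows that

$$\phi(g\tau_{p_a^1}g^{-1})=\text{constant}+q_a(g*x_a).$$

A conjugate $h_i$ acts by $u\mapsto u+\pi_i(u+y_i)$, where $y_i$ can be any point in the orbit of $x_i$ in $\bar N_0$. Choose $y_o,y_{o'}$ mapping to $\bar y_o,\bar y_{o'}$ when all $t_i$ are set equal to $1$. Then

$$q_a(h_o*u)+q_a(u)=\bigl(\pi_a\pi_o(u+y_o)\bigr)\cdot y_o.$$

By induction, starting from the last factor,

$$\sum_{A\subset I\setminus\{o\}}h_A*x_a=\Bigl(\prod_{i\in I\setminus\{o\}}\pi_i\Bigr)(x_a+y_{o'}).$$

Constant terms occur an even number of times and cancel. So the required sum is

$$\Bigl(\Bigl(\prod_{i\in I\cup\{a\}}\pi_i\Bigr)(x_a+y_{o'})\Bigr)\cdot y_o=\bar B_0(x_a+\bar y_{o'},\bar y_o),$$

which equals $1$ by (6). ∎

### 7.3. Proof of (7)

For a function $f$ of $d$ variables, put

$$\|f\|^{2^d}=\mathbb E_{\mathbf p^0,\mathbf p^1}\prod_\omega f^{(\omega)}(\mathbf p^\omega),$$

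where $f^{(\omega)}$ is $f$ or $\bar f$ according to the parity of $|\omega|$. Repeated use of Cauchy–Schwarz gives the *box inequality*: $|\mathbb E\,f\prod_if_i|\le\|f\|$ whenever $|f_i|\le1$ and $f_i$ is independent of the $i$-th variable.

Take $f=1_Y\mathbf e(Q)$. It suffices to bound $\|f\|$. Terms with some $p_i^0=p_i^1$ contribute $O_n(\exp(-\ell^5/2))$.

Fix $\mathbf p^0$. Call $\mathbf q=(q_i)_{i\in I\cup\{a\}}$ *admissible* if $\mathbf p^0$ and $(\mathbf q,q_b)$ span a cube in $Y$ for some $q_b$. For each admissible $\mathbf q$, choose $\phi_{\mathbf q}$ as in Lemma 8, and let $H_{\mathbf q}$ be the group of Lemma 10. Define

$$\Theta(\mathbf q,q_b)=\begin{cases}(-1)^{\phi_{\mathbf q}(\sigma_{q_b})}&\text{if $\mathbf q$ is admissible and }\sigma_{q_b}\in H_{\mathbf q},\\0&\text{otherwise.}\end{cases}$$

By Lemma 7, Proposition 9 and Lemma 10, the product over a cube equals $\Theta(\mathbf p^1)$ times factors bounded by $1$, each independent of some coordinate of $\mathbf p^1$. By the box inequality it remains to bound

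$$\|\Theta\|^{2^d}=\mathbb E_{\mathbf q^1,\mathbf q^2}\Bigl|\mathbb E_{q_b}\prod_{\omega\in\{1,2\}^{I\cup\{a\}}}\Theta(\mathbf q^\omega,q_b)\Bigr|^2.\tag{14}$$

Again discard the terms with some $q_i^1=q_i^2$. Fix all coordinates of $\mathbf q^1,\mathbf q^2$ except $q_a^1$. Only those $q_a^1$ for which every $\mathbf q^\omega$ is admissible contribute.

Let $L$ be the fixed field of $\bigcap_\omega H_{\mathbf q^\omega}$. By Lemma 10, it is independent of $q_a^1$ and has degree $D=(\log X)^{o(1)}$. By the same lemma,

$$\eta=(-1)^{\sum_\omega\phi_{\mathbf q^\omega}}$$

is a character of $G_L$. The inner sum in (14) is the sum of $\eta$ over a fixed set of primes of $L$. There is one such prime, of norm $\mathrm Nq_b$, for each $q_b$ with $\sigma_{q_b}\in G_L$.

We claim that $\eta$ ramifies above $q_a^1$. Take the elements $h_A\tau_{q_a^1}h_A^{-1}$ given by Lemma 11 for $\mathbf q^1$. They are inertia elements lying in $G_L$. Sum each $\phi_{\mathbf q^\omega}$ over them.

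* If $\omega_a=2$, every term vanishes.
* If $\omega_i=2$ for some $i\in I$, then $h_i$ maps trivially to the central extension attached to $\mathbf q^\omega$. So the terms cancel in pairs.
* If $\omega=(1,\dots,1)$, the sum is $1$.

This proves the claim. The only other primes of $\mathcal P_a$ above which $\eta$ can ramify are the fixed primes $p_a^0$ and $q_a^2$. So different $q_a^1$ give different characters.

The field cut out by $\eta$ has degree $2D$ and ramifies only above a set of rational primes with product $X^{O_n(1)}$. The standard discriminant bound [Se, §1] therefore allows $\log\Delta\ll_nD^2\log X$ in Lemma 3.

Both $\log|\mathcal P_a|$ and $\log|\mathcal P_b|$ are $\gg(\log X)^{0.9}$. So (2) applies with $t\le(\log X)^{0.2}$, and the remaining part of (14) is $O_n(\exp(-\sqrt{\log X}))$.

This proves (7), and with it Proposition 5, Proposition 2 and Theorem A. ∎

## 8. Proofs of the applications

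**Proof of Theorem B.** By Faltings' theorems, for $E$ large enough,

$$V_2A\otimes E=\bigoplus_{\iota:Z\to E}V_\iota\otimes U_\iota.$$

Here the $V_\iota$ are absolutely irreducible and pairwise non-isomorphic, and the $U_\iota$ are the simple $D\otimes E$-modules. The Kummer local conditions decompose accordingly and are self-dual under a polarization. The corank in question is $\sum_\iota\dim\operatorname{Sel}(V_\iota\chi)\dim U_\iota$.

In types I, II and III, each $V_\iota$ is self-dual and its two Selmer groups coincide. By Theorem A they have dimension at most one for almost all $\chi$. This gives the bounds for types I and II.

In type II, $A^\chi(F)\otimes\mathbb Q$ is a vector space over $D$, and $\dim_{\mathbb Q}D=4[Z:\mathbb Q]$. The corank bound therefore forces it to vanish.

In type III, the Rosati involution is the canonical involution of a quaternion algebra, so it is adjoint to an alternating form on $U_\iota$. Since the Weil pairing is alternating, the form on $V_\iota$ is symmetric. Theorem A then gives vanishing.

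In type IV, $V_\iota^\vee\cong V_{\bar\iota}\not\cong V_\iota$, so it suffices to show that the right side of (1) is zero. The global invariants and those at finite places vanish. What remains is the difference between the multiplicities of $U_\iota$ in the extensions to $E$ of

$$\operatorname{Lie}(A^\chi)\qquad\text{and}\qquad\bigoplus_{v\mid\infty}H_1(A^\chi(\bar F_v),\mathbb Q)^{G_v}.$$

Both are $D$-vector spaces of dimension $[F:\mathbb Q]\dim A$ over $\mathbb Q$, so they are isomorphic. ∎

**Proof of Theorem C.** Let $f_\chi$ be the CM newform of weight $k$ with $L(f_\chi,s)=L(\psi\chi,s)$. Its $2$-adic representation $V(f_\chi)(k/2)$ is induced from $V\chi$, for a fixed one-dimensional representation $V$ of $G_K$.

Use the Bloch–Kato local conditions. In (1), the global terms vanish by purity, and the complex place contributes $-1$. The places above $2$ contribute $\dim D_{\rm dR}/\mathrm{Fil}^0=1$, since the Hodge–Tate weights are $k/2$ and $1-k/2$. The other places contribute zero.

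So the two Selmer groups have the same dimension. A one-dimensional representation is not symplectic. Theorem A and Shapiro's lemma therefore give $H^1_f(\mathbb Q,V(f_\chi)(k/2))=0$ for almost all $\chi$.

By [BT, Theorem 3.1], for any CM newform $f$ of even weight $k$ on $\Gamma_1(N)$ and any prime, the vanishing of this Selmer group implies $L(f,k/2)\ne0$. ∎

**Proof of Theorem D.** Take $V=\mathbb Q_2$, with $\mathcal L_v=H^1(G_v,V\chi_v)$ for all $v\in S$. By the local Euler characteristic formula, the right side of (1) is at least $[F:\mathbb Q]-\#\{v\mid\infty\}\ge0$. So Theorem A gives $\operatorname{Sel}^\vee(\chi)=0$ for almost all $\chi$.

Let $L$ be the quadratic extension cut out by $\chi$. By Kummer theory, the $\chi$-part of the kernel of

$$\mathcal O_L^\times\otimes\mathbb Q_2\longrightarrow\bigoplus_{w\mid2}H^1(L_w,\mathbb Q_2(1))$$

injects into $\operatorname{Sel}^\vee(\chi)$, so it vanishes. The invariant part is the corresponding kernel for $F$. The dimensions of these two kernels are the Leopoldt defects of $L$ and $F$. ∎

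## References

[BFM] A. Bartel, S. Frengley, A. Morgan, *On 2-Selmer distributions for abelian varieties with extra endomorphisms*, arXiv:2612.02246.

[BKLS] M. Bhargava, Z. Klagsbrun, R. Lemke Oliver, A. Shnidman, *3-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field*, Duke Math. J. 168 (2019).

[BT] A. Burungale, Y. Tian, *A rank zero $p$-converse to a theorem of Gross–Zagier, Kolyvagin and Rubin*, arXiv:2506.03465.

[CFD] C. Castillo, A. de Faveri, A. Dunn, *Non-vanishing for quartic Hecke $L$-functions and ranks of elliptic curves*, arXiv:2604.01316.

[H] K. Hopkins, *Split-CM points and central values of Hecke L-series*, arXiv:1005.1240.

[KMR] Z. Klagsbrun, B. Mazur, K. Rubin, *Disparity in Selmer ranks of quadratic twists of elliptic curves*, Ann. of Math. 178 (2013).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

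[O] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint, September 2026, github.com/openai/math.

[P] A. Pacetti, *A formula for the central value of certain Hecke $L$-functions*, J. Number Theory 113 (2005).

[R] H. Rademacher, *On the Phragmén–Lindelöf theorem and some applications*, Math. Z. 72 (1959).

[Se] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[S1] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I*, arXiv:2207.05674.

[S2] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II*, arXiv:2207.05143.

[S3] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv:2503.17619.
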